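\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\vL}{\vec L}
\newcommand{\cV}{\mathcal V}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Near-Optimal Linear Sketches for\\ Directed Spectral Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear sketches of near-linear size yield cut sparsifiers of undirected
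graphs (Ahn, Guha, and McGregor, PODS'12), even under arbitrary weight
updates (Lin, Mirrokni, and Woodruff, 2026), and spectral sparsifiers of
unweighted graphs (Kapralov et al., FOCS'14). Eulerian directed graphs
also have spectral sparsifiers of near-linear size (Cohen et al.,
STOC'17), but we know of no earlier subquadratic sketch that finds them.

We show that the right exponent is $4/3$. For graphs whose nonzero
weights agree within a factor of two,
$\tO(n^{4/3}\eps^{-2/3}+n\eps^{-2})$ linear measurements suffice, and for
$\eps\ge n^{-1/2}$ every linear sketch needs this many, up to a factor
$n^{o(1)}$. The sketch gives a one-pass algorithm with the same number of
bits for dynamic streams of weighted arc insertions and deletions. In
general turnstile streams of polynomial length, the lower bound holds in
bits for every one-pass algorithm, linear or not.
\end{abstract}

\section{Introduction}\label{sec:intro}

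A sparsifier replaces a graph by one with few edges that gives nearly the
same answers to a large family of queries. For an undirected graph on $n$
vertices, $\tO(n/\eps^2)$ edges preserve all cuts~\cite{BK96} and even the
Laplacian quadratic form~\cite{ST11,SS11}. Cohen et al.~\cite{CKP17} found
the corresponding notion for directed graphs. They proved that every
\emph{Eulerian} graph, in which weighted in-degree equals weighted
out-degree at each vertex, has a spectral sparsifier with $\tO(n/\eps^2)$
arcs. Laplacian systems of general directed graphs reduce to Eulerian
ones, so these sparsifiers underlie the fast algorithms for stationary
distributions, hitting times, and personalized PageRank.

A central goal of graph sketching is to compute sparsifiers from about as
many linear measurements as they have edges, since such measurements can
be maintained under deletions. For undirected graphs the picture is now
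nearly complete. Near-linear sketches give cut sparsifiers~\cite{AGM12}
and spectral sparsifiers~\cite{KLM17} of unweighted graphs. Under
arbitrary weight updates, Lin, Mirrokni, and Woodruff~\cite{LMW26},
improving on~\cite{CKL22}, reached the optimal $\tO(n/\eps^2)$ bits for
cuts. Spectral sparsification with arbitrary weights takes
$\widetilde\Theta(n^{6/5})$ measurements~\cite{CKL22,CCY26}. Thus the only
obstacle in the undirected case is a wide range of weights.

Much less is known for directed graphs. A directed cut of an Eulerian
graph has half the weight of the undirected cut, so cuts are covered
by~\cite{LMW26}. Spectral sparsifiers can be maintained under insertions
by repeatedly merging and sparsifying. With deletions, we are aware of no
one-pass algorithm that uses $O(n^{2-c})$ space for any $c>0$, even for
unweighted graphs. We therefore ask:
\begin{quote}
\emph{How many linear measurements does directed spectral sparsification
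take? Are near-linearly many enough when the weights are nearly uniform,
as they are for undirected graphs?}
\end{quote}

\subsection{Our results}\label{sec:results}

We determine the answer up to a factor $n^{o(1)}$. Write
$b_{uv}=\one_u-\one_v$. For a real vector $g$ indexed by arcs, its
divergence, directed Laplacian, and undirected Laplacian are
\[
 \partial g=\sum_{(u,v)}g_{uv}b_{uv},\qquad
 \vL(g)=\sum_{(u,v)}g_{uv}b_{uv}\one_u^\top,\qquad
 L(g)=\sum_{(u,v)}g_{uv}b_{uv}b_{uv}^\top .
\]
A graph $w\ge0$ is Eulerian if $\partial w=0$. A matrix $\widehat L$ is an
\emph{$\eps$-approximation} of $w$ if
\begin{equation}\label{eq:approx}
 \bigl|x^\top(\widehat L-\vL(w))y\bigr|\le
 \eps\sqrt{x^\top L(w)x\cdot y^\top L(w)y}\qquad\text{for all }x,y\in\R^n.
\end{equation}
For Eulerian graphs this is the notion of~\cite{CKP17}, up to a factor of
two in $\eps$. Put
\[
 D(n,\eps)=n^{4/3}\eps^{-2/3}+n\eps^{-2}.
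\]

\begin{theorem}\label{thm:upper}
Let $0<\eps<1$ and $W>0$. There is a linear sketch with $\tO(D(n,\eps))$
rows such that, for every directed graph $w$ with nonzero weights in
$[W,2W]$, a polynomial-time decoder returns an $\eps$-approximation of $w$
with probability at least $1-1/n$. For polynomially bounded integer
weights, it uses $\tO(D(n,\eps))$ bits and $\tO(1)$ time per update. The
same bounds hold for all polynomially bounded integer weights in dynamic
streams, where each deletion names the weight of the deleted arc.
\end{theorem}

The output is $\vL(\widehat w)$ for a signed reweighting $\widehat w$ of
$\tO(D(n,\eps))$ arcs of the input. If the input is Eulerian, an Eulerian
graph with nonnegative weights and $\tO(n/\eps^2)$ arcs can be extracted
from this output offline (Appendix~\ref{app}). That graph need not be a
subgraph of the input.

\begin{theorem}\label{thm:lower}
Let $n^{-1/2}\le\eps\le1/10$. Consider computing an $\eps$-approximation
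of an Eulerian graph with probability at least $2/3$.
\begin{enumerate}[label=(\alph*)]
\item Every real linear sketch needs $D(n,\eps)/n^{o(1)}$ rows, even if
all nonzero weights lie in $[1,2]$.
\item Every one-pass algorithm for general turnstile streams needs
$D(n,\eps)/n^{o(1)}$ bits, even if the stream length and the weights are
bounded by a fixed polynomial in $n$ and no weight is ever negative.
\end{enumerate}
\end{theorem}

For $\eps<n^{-1/2}$, the bounds at $\eps=n^{-1/2}$ already give
$n^{2-o(1)}$. Table~\ref{tab} places the results beside the undirected
ones.

\begin{table}[ht]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Sparsifier & Input & Bound\\
\midrule
\cite{LMW26} & cut & general turnstile & $\tO(n)$ bits\\
\cite{KLM17} & undirected spectral & dynamic stream & $\tO(n)$ bits\\
\cite{CKL22,CCY26} & undirected spectral & arbitrary weights
 & $\widetilde\Theta(n^{6/5})$ rows\\
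\midrule
This work & Eulerian spectral & weights in $[1,2]$ & $n^{4/3\pm o(1)}$ rows\\
This work & Eulerian spectral & dynamic stream & $\tO(n^{4/3})$ bits\\
This work & Eulerian spectral & general turnstile & $\ge n^{4/3-o(1)}$ bits\\
\bottomrule
\end{tabular}
\caption{Sketching and one-pass streaming bounds for a small constant $\eps$.}
\label{tab}
\end{table}

\paragraph{Scope.}
Theorems~\ref{thm:upper} and~\ref{thm:lower}(a) match in the same model.
The two streaming bounds concern different models. The graphs in
Theorem~\ref{thm:lower}(b) also contain arcs of polynomially smaller
weight, which Theorem~\ref{thm:upper} does not allow in a general
turnstile stream. We prove neither an upper bound for unrestricted weights
in that model nor a bit lower bound for unweighted graphs.

\paragraph{Presentation.}
Sections~\ref{sec:alg}--\ref{sec:correct} prove Theorem~\ref{thm:upper}.
Sections~\ref{sec:long} and~\ref{sec:lower} prove Theorem~\ref{thm:lower}
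and can be read independently of them.

\subsection{Technical overview}\label{sec:overview}

\paragraph{Where the exponent comes from.}
Arrange $\ell$ layers of $d$ vertices in a ring, and join consecutive
layers by arcs of weight about one in both directions. In an Eulerian
graph of this shape, the same net flow $\varphi$ passes from each layer to
the next. No cut reveals $\varphi$. However, let $x$ and $y$ be the cosine
and sine of the position on the ring. Both have energy $O(d^2/\ell)$, and
$x^\top\vL y-y^\top\vL x\approx2\pi\varphi$. An $\eps$-approximation
therefore determines $\varphi$ to within $O(\eps d^2/\ell)$.

If the weights fluctuate by constants, the standard deviation of $\varphi$
is about $d/\sqrt\ell$. This exceeds the tolerance when
$\ell\gg\eps^2d^2$, that is, when $d\ll n^{1/3}\eps^{-2/3}$. Recovering
the whole ring costs about $nd$ measurements. We show that nothing
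substantially cheaper works, and that no other graph is harder.

\paragraph{Correcting divergences in color classes.}
Offline algorithms partition the graph into clusters of small
effective-resistance diameter, drop half of the arcs in each, and repair
the divergence within the cluster. A sketch does not know the clusters, so
it cannot store their divergences. We instead color the vertices randomly
with $k$ colors and store the divergence of the subgraph between each pair
of colors. This takes $O(nk)$ numbers. Within each such class we recover
the cuts that have polylogarithmically many edges, and we use the
components of what remains as clusters.

The key fact is that two vertices that are well connected within one class
have resistance $\tO(1/k+n/k^3)$ in the whole graph
(Lemma~\ref{lem:res}). Making this about $\eps^2$ gives
$k\approx\eps^{-2}+n^{1/3}\eps^{-2/3}$.

\paragraph{A circulation that the sketch cannot see.}
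For the lower bound, fix the row space $\cV$ of a sketch and place the
vertices on the ring at random. We want a flow of small norm that winds
around the ring and is orthogonal to $\cV$. By duality, it suffices to show
that every $f\in\cV$ obeys the inequality that gradients obey: its energy
between the first and last layers is at most about $\ell$ times its energy
along the path joining them (Proposition~\ref{prop:long}).

We first reweight a few pairs, so that every pair has small leverage
relative to a random layer. Matrix concentration then shows that a vertex
sees any two layers alike, and a second application shows that a whole
layer does. This lets us move one end of a long connection across $m$
layers while losing only $O(\log n)$ beyond the unavoidable factor $m$.
Recursion gives a total loss of $n^{o(1)}$.

\paragraph{From sketches to streams.}
We feed the algorithm polynomially many batches of random signs. Given its
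memory states, the batches are independent, and their average covariance
is small only on a subspace whose dimension is about the memory size. Their
sum is close to Gaussian after slight smoothing, so this subspace plays the
role of $\cV$.

\subsection{Related work}\label{sec:related}

\paragraph{Eulerian sparsification.}
Later constructions have reduced the size and running time
of~\cite{CKP17}; see~\cite{CGP18,JSS25,PSZZ26}. Halving the arcs by random
circulations comes from Chu et al.~\cite{CGP18}. Bounding the matrix
variance by the resistance diameter of clusters comes from Jambulapati et
al.~\cite{JSS25}, and Lemma~\ref{lem:level} is a version of their argument.

\paragraph{Graph sketches.}
Lemma~\ref{lem:spec} is the algorithm of Kapralov et al.~\cite{KLM17},
adapted to weights in $[1,2]$. Reading edges through the cuts of a
Gomory--Hu tree follows~\cite{AGM12,LMW26}. Vertex sampling was used for
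vertex connectivity~\cite{GMT15}, spanners~\cite{FKN21}, and weighted
spectral sparsifiers~\cite{CKL22}.

\paragraph{Lower bounds.}
Chains of dense blocks were proposed as hard instances for spanners
in~\cite{FKN21} and analyzed for restricted sketches
in~\cite{CKL22,AKY23}. Those arguments hide one long edge, whereas ours
hides a circulation. The closest result is the $\Omega(n^{6/5})$ bound of
Chen, Chen, and Yang~\cite{CCY26} for arbitrary sketches of weighted
undirected graphs, which we do not use. Our reweighting is in the spirit
of~\cite{CLM15}. Reductions from streams to linear sketches appear
in~\cite{LNW14,HLY19,JLY26}. We borrow the idea of conditioning on the
states between many random batches and give a direct proof for our problem.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Model and notation.}
The vertex set is $[n]$, with $n$ sufficiently large. A linear sketch is a
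random matrix, independent of the input, together with a decoder that sees
the matrix and its product with $w$. A general turnstile stream is a fixed
sequence of polynomially many integer weight updates, each of polynomial
magnitude. A vector $g$ with $\partial g=0$ is a \emph{circulation}. We
write $\circ$ for the entrywise product, $L_H$ for the Laplacian of an
unweighted graph $H$, and $\preceq$ for the semidefinite order.

\subsection{Concentration inequalities}

For a large absolute constant $C_0$ and $\kappa=C_0\sqrt{\log n}$, each of
the following standard statements fails with probability at most $n^{-30}$.
All matrices have dimension at most $n^2$.

\begin{enumerate}[label=(C\arabic*)]
\item\label{c:chern} A sum of independent $[0,b]$-valued variables with
mean at most $\mu$ is at most $2\mu+C_0b\log n$.
\item\label{c:khin} Let $\xi_i$ be independent uniform signs. If
$\norm{\sum Z_iZ_i^\top},\norm{\sum Z_i^\top Z_i}\le v$, then
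$\norm{\sum\xi_iZ_i}\le\kappa\sqrt v$~\cite{Tro12}. In particular, if
$0\preceq Y_i\preceq aM$ and $\sum Y_i\preceq bM$, then
$\pm\sum\xi_iY_i\preceq\kappa\sqrt{ab}\,M$.
\item\label{c:lev} Let $K\succeq L_H$. Keep each edge $e$ of $H$
independently with probability
$p_e\ge\min\{1,C_0b_e^\top K^+b_e\log n\}$ and give it weight $1/p_e$. The
resulting Laplacian $\widetilde L$ satisfies
$\pm(\widetilde L-L_H)\preceq K/2$~\cite{SS11,Tro12}.
\item\label{c:cs} CountSketch with $O(\alpha^{-2}\log n)$ counters
estimates a given coordinate of a fixed vector $h$ to within
$\alpha\norm h_2$~\cite{CCF04}.
\end{enumerate}

We also need a small-ball bound.

\begin{lemma}[{\cite[Corollary~2.4]{RV13}}]\label{lem:ball}
Let $X$ be uniform on $\{-1,1\}^N$ and let $P$ be an orthogonal projection
of rank $r$. For every $\mu\in\R^N$,
$\Pr[\norm{P(X-\mu)}^2<r/4]\le2e^{-cr}$, where $c>0$ is absolute.
\end{lemma}

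\section{The algorithm}\label{sec:alg}

If $w$ is a sum of graphs, then by Cauchy--Schwarz the sum of their
$\eps$-approximations is an $\eps$-approximation of $w$. We therefore
sketch the arcs $(u,v)$ with $u<v$ and those with $u>v$ separately. In a
dynamic stream we also separate the weight ranges $[2^i,2^{i+1})$. The
pieces need not be Eulerian, and we never assume that they are. After
scaling, we have one coordinate $w_e\in\{0\}\cup[1,2]$ for each pair $e$,
with a known direction. We call the nonzero coordinates edges.

\subsection{Parameters}

With $C$ the constant of Lemma~\ref{lem:res} and $C'$ sufficiently large,
set
\begin{gather*}
 J=\lceil40\log_2n\rceil,\qquad \Lambda=\lceil C\log^2n\rceil,\qquad
 k=\bigl\lceil C'(n^{1/3}\eps^{-2/3}\log n+\eps^{-2}\log^5n)\bigr\rceil,\\
 \rho=C\Bigl(\frac{\log^2n}{k}+\frac n{k^3}\Bigr),\qquad
 \eta=\kappa\sqrt{28\rho}.
\end{gather*}
Then $\eta\le\eps/(2J)$. If $k>n/\log^2n$, we store $w$ exactly, within the
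claimed bound.

\subsection{The three tables of a class}

Draw independent uniform signs $\xi_j(e)$ for all pairs $e$ and levels
$0\le j<J$. Let $I_j(e)$ be the indicator that
$\xi_0(e)=\dots=\xi_{j-1}(e)=-1$. At each level, color the vertices
independently and uniformly with $k$ colors. For an unordered pair of
colors $c=\{a,b\}$, possibly equal, \emph{class} $c$ consists of the pairs
whose endpoints have colors $a$ and $b$. Let $V_c$ be the set of vertices
with these colors, and let a subscript $c$ denote restriction to the class.
For each level $j$ and class $c$, we store three tables with independent
randomness:
\begin{enumerate}
\item the \emph{cut table}, the sketch of Lemma~\ref{lem:cut} applied to
$(I_j\circ w)_c$;
\item the \emph{routing table}, the sketch of Lemma~\ref{lem:spec} applied
to $(I_j\circ w)_c$;
\item the \emph{divergence table}, the vector
$\partial(\xi_j\circ I_j\circ w)_c$.
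\end{enumerate}
Each has $\tO(|V_c|)$ rows, and $\sum_c|V_c|=nk$. Hence the sketch has
$\tO(nk)=\tO(D(n,\eps))$ rows. An update affects one class per level.

\subsection{Recovery: peel, route, and halve}

The decoder visits the levels in order. Let $w^j$ be $I_j\circ w$ with all
edges recovered at earlier levels set to zero. By linearity, recovered
edges can be subtracted from any table.

\paragraph{Peel.}
In each class, use the cut table to recover a set of edges of $w^j$ with
their exact weights. Let $a^j$ be the vector of all these weights, and put
$r^j=w^j-a^j$. By definition,
\begin{equation}\label{eq:half}
 r^j=2w^{j+1}+\xi_j\circ r^j .
\end{equation}

\paragraph{Route.}
From the routing table, compute a reweighted subgraph $\widetilde r_c$ of
$r^j_c$ with $L(r^j_c)\preceq L(\widetilde r_c)\preceq6L(r^j_c)$. Define
the electrical routing operator $T_c$ by
\[
 (T_cp)_f=\widetilde r_c(f)\,b_f^\top L(\widetilde r_c)^+p .
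\]
If $p$ sums to zero on each component of $r_c^j$ and vanishes elsewhere,
then $\partial(T_cp)=p$. Read $\partial(\xi_j\circ r^j_c)$ from the
divergence table and set $h^j=\sum_cT_c\,\partial(\xi_j\circ r^j_c)$.

\paragraph{Output.}
Return $\vL(\widehat w)$, where $\widehat w=\sum_{j<J}2^j(a^j+h^j)$.

\section{Local sketch guarantees}\label{sec:local}

In the first two lemmas, $w$ is a fixed vector with entries in
$\{0\}\cup[1,2]$ on the pairs of a set of $n'\le n$ vertices, and $H$ is
its support graph. Both decoders run in polynomial time.

\subsection{A coarse undirected approximation}

\begin{lemma}[after~\cite{KLM17}]\label{lem:spec}
From a linear sketch with $\tO(n')$ rows one can compute, with probability
at least $1-n^{-20}$, a positive reweighting $\widetilde w$ of $\tO(n')$
edges of $H$ with $L(w)\preceq L(\widetilde w)\preceq6L(w)$.
\end{lemma}
\begin{proof}
Let $\gamma_i=n2^{-i}$ and $K_i=L_H+\gamma_iI$. We construct matrices
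$\widetilde K_i$, each a Laplacian plus $\gamma_iI$, with
$\frac12K_i\preceq\widetilde K_i\preceq\frac32K_i$. Start with
$\widetilde K_0=nI$. Stage $i+1$ has fresh nested samples of the pairs at
rates $1,\frac12,\frac14,\dots$ down to $n^{-2}$. For each sample, with
indicator vector $\iota$, it stores for every vertex $v$ a CountSketch of
$(\iota_fw_fb_f(v))_f$. All vertices use the same CountSketch matrix.

For a pair $e$, compute $x=\widetilde K_i^{-1}b_e$ and
$\tau_e=b_e^\top x$. Since
$\frac12K_{i+1}\preceq\widetilde K_i\preceq3K_{i+1}$, the ratio of $\tau_e$
to $b_e^\top K_{i+1}^{-1}b_e$ lies in $[\frac13,2]$. Let $p_e$ be the least
rate that is at least $\min\{1,8C_0\tau_e\log n\}$. Combining the vertex
sketches at this rate with coefficients $x_v$ gives a CountSketch of
$h=(\iota_fw_fb_f^\top x)_f$.

We have $\sum_{f\in H}(b_f^\top x)^2\le2\tau_e$, and
$|b_f^\top x|\le\tau_e$ by the maximum principle. So~\ref{c:chern} gives
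$\norm h_2^2=O(\tau_e^2\log n)$. By~\ref{c:cs}, $O(\log^2n)$ counters
estimate $h_e=\iota_ew_e\tau_e$ to within $\tau_e/3$. This decides whether
$e$ is a sampled edge. We thus learn an independent sample of $H$ with
probabilities $p_e$. It has $O(n'\log n)$ edges and, by~\ref{c:lev}, gives
$\widetilde K_{i+1}$.

Stop once $\gamma_i\le n^{-2}$. The nonzero eigenvalues of $L_H$ are at
least $n^{-2}$, so~\ref{c:lev} applies to the last sample with $K=L_H$. Its
Laplacian lies between $\frac12L_H$ and $\frac32L_H$. Multiply it by four
and use $L_H\preceq L(w)\preceq2L_H$.
\end{proof}

\subsection{Recovering the small cuts}

\begin{lemma}\label{lem:cut}
From a linear sketch with $\tO(n')$ rows one can compute, with probability
at least $1-n^{-20}$, a set of $O(\Lambda n')$ edges with their exact
weights such that the endpoints of every other edge are
$\Lambda$-edge-connected in $H$.
\end{lemma}
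\begin{proof}
Compute $\widetilde w$ by Lemma~\ref{lem:spec}. A cut with $t$ edges of $H$
has $\widetilde w$-weight between $t$ and $12t$. Number the pairs by
distinct positive integers $\mathrm{id}(e)\le n^2$, and let each vertex $v$
also store $\sum_eb_e(v)w_e\,\mathrm{id}(e)^i$ for $0\le i<24\Lambda$.
Summing over a vertex set gives the same power sums for its signed cut
vector. If that vector has at most $12\Lambda$ nonzero entries, these sums
determine it, and Prony's method recovers it.

Do this for each fundamental cut of weight at most $12\Lambda$ in a
Gomory--Hu tree of $\widetilde w$. An edge that crosses none of these cuts
has connectivity above $12\Lambda$ in $\widetilde w$, and hence above
$\Lambda$ in $H$.
\end{proof}

\subsection{Connectivity in a class forces small resistance}

\begin{lemma}\label{lem:res}
There is an absolute constant $C$ with the following property. Let $H$ be a
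simple graph on $[n]$ and let $k\le n/\log^2n$. Color the vertices
independently and uniformly with $k$ colors. With probability at least
$1-n^{-20}$, any two vertices that are $\Lambda$-edge-connected in some
$H[V_c]$ have effective resistance at most $\rho$ in $H$.
\end{lemma}
\begin{proof}
Fix a class $c$ and vertices $u,v$ whose resistance is finite and exceeds
$\rho$. Let $S=V_c\cup\{u,v\}$, so each other vertex lies in $S$
independently with probability at most $2/k$. We find a cut of $H[S]$ with
fewer than $\Lambda$ edges that separates $u$ from $v$. There is a
potential $x\in[0,1]^n$ with $x_u=0$, $x_v=1$, and energy
\[
 \mathcal E=x^\top L_Hx<\frac1\rho\le
 \min\Bigl\{\frac k{C\log^2n},\ \frac{k^3}{Cn}\Bigr\}.
\]
The cut will be $\{a:x_a<t\}$ for a threshold $t\in(0,1)$. We exclude three
sets of thresholds.

\emph{Thresholds near a sampled vertex.}
By~\ref{c:chern}, $|S|\le8n/k$. Put $\delta=k/(64n)$. The thresholds within
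$\delta$ of some $x_a$ with $a\in S$ have measure at most $1/4$. Call an
edge $f$ \emph{long} if $|b_f^\top x|>\delta$. At all remaining thresholds,
every crossing edge of $H[S]$ is long.

\emph{Crowded thresholds.}
Let $B_t$ be the bipartite graph of all long edges of $H$ that cross $t$.
Then
\[
 \int_0^1|B_t|\,dt=\sum_{f\text{ long}}|b_f^\top x|
 \le\frac{\mathcal E}\delta\le\frac{64k^2}C .
\]
So the thresholds with $|B_t|>k^2$ have measure at most $64/C$.

\emph{Thresholds with a sampled hub.}
Call $a$ a \emph{hub at $t$} if its degree in $B_t$ exceeds $k$, and let
$\mu_a$ be the measure of such $t$. The last display gives
$\sum_a\mu_a\le128k/C$. A hub at $t$ satisfies $k(x_a-t)^2\le\mathcal E$,
so $\mu_a\le2/(\sqrt C\log n)$. By~\ref{c:chern},
$\sum_{a\in S}\mu_a\le1/4$ when $C$ is large.

Some threshold avoids all three sets. It remains to count the crossing
edges. Fix any $t$ with $|B_t|\le k^2$ and delete the hubs from $B_t$.
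Reveal $S$ on the lower side first. By~\ref{c:chern}, the sampled lower
vertices have total degree $O(k\log n)$, and each upper vertex has
$O(\log n)$ sampled neighbors. Now reveal the upper side. The number of
edges inside $S$ is a sum of terms of size $O(\log n)$ with mean
$O(\log n)$, so it is $O(\log^2n)$. The forced vertices $u,v$ change only
the constants, which do not depend on $C$. Thus the count is below
$\Lambda$ for large $C$. There are at most $n$ distinct graphs $B_t$, so we
have applied~\ref{c:chern} $O(n^6)$ times over all choices of $c,u,v$.
\end{proof}

\section{Preserving the directed Laplacian}\label{sec:correct}

\subsection{The error of one level}

The vector $w^j$ is independent of the coloring and of the sketch
randomness at level $j$. Hence the lemmas of Section~\ref{sec:local} apply,
and we assume their conclusions. Edge connectivity is transitive and all
weights are at least one. Therefore any two vertices in one component of
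some $r^j_c$ have resistance at most $\rho$ in $w^j$. The vectors $r^j$ and
$\widetilde r_c$ are independent of $\xi_j$, and we fix them.

\begin{lemma}\label{lem:level}
Let $L=L(w^j)$ and $g^j=\xi_j\circ r^j-h^j$. With probability at least
$1-2n^{-30}$ over $\xi_j$,
\[
 |x^\top\vL(g^j)y|\le\eta\sqrt{x^\top Lx\cdot y^\top Ly}\quad\text{for all }x,y,
 \qquad\text{and}\qquad 2L(w^{j+1})\preceq(1+\eta)L .
\]
\end{lemma}
\begin{proof}
Write $r=r^j$. For an edge $e$ of $r_c$, put $g_e=r(e)(\one_e-T_cb_e)$.
This is a circulation inside the component of $r_c$ that contains $e$, and
$g^j=\sum_e\xi_j(e)g_e$.

Let $\omega$ be any vector on the edges of $r_c$. Put
$\widetilde L=L(\widetilde r_c)$ and
$p=\partial(\widetilde r_c\circ\omega)$. Then
$\ip{T_cb_e}\omega=b_e^\top\widetilde L^+p$ and
$p^\top\widetilde L^+p\le\sum_f\widetilde r_c(f)\omega_f^2$. Using
$r(e)\le2$ and $L(r_c)\preceq\widetilde L$, we get
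\begin{equation}\label{eq:contract}
 \sum_{e\in r_c}\ip{g_e}\omega^2
 \le4\sum_er_c(e)\omega_e^2+4p^\top\widetilde L^+L(r_c)\widetilde L^+p
 \le4\sum_f\bigl(r_c(f)+\widetilde r_c(f)\bigr)\omega_f^2 .
\end{equation}

Choose a root $o$ in each component of $r_c$. A circulation $g$ in that
component pairs to zero with the gradients of $x$ and of $x\circ y$. Hence
\begin{equation}\label{eq:two-forms}
 x^\top\vL(g)y=\sum_{(u,v)}g_{uv}(x_u-x_v)(y_u-y_o),\qquad
 y^\top\vL(g)x=-\sum_{(u,v)}g_{uv}(x_u-x_v)(y_v-y_o).
\end{equation}
In particular, $\vL(g_e)$ annihilates $\ker L$ on both sides. Let $(y^i)$
be the columns of $L^{+/2}$. Then $\sum_i(y^i_u-y^i_o)^2$ is the resistance
between $u$ and $o$, which is at most $\rho$. Apply~\eqref{eq:contract}
with $\omega_{uv}=(x_u-x_v)(y^i_u-y^i_o)$ and sum over $i$ and $c$:
\[
 \sum_e\norm{L^{+/2}\vL(g_e)^\top x}^2
 \le4\rho\sum_cx^\top\bigl(L(r_c)+L(\widetilde r_c)\bigr)x\le28\rho\,x^\top Lx .
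\]
The second identity in~\eqref{eq:two-forms} gives the same bound with
$\vL(g_e)$ in place of its transpose. Now~\ref{c:khin}, applied to
$Z_e=L^{+/2}\vL(g_e)L^{+/2}$, proves the first claim.

For the second, the matrices $r(e)b_eb_e^\top$ are each at most $2\rho L$
and sum to at most $L$. By~\ref{c:khin},
$-L(\xi_j\circ r)\preceq\eta L$. Combine this with~\eqref{eq:half}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

With probability at least $1-n^{-10}$, the lemmas hold at all levels and in
all classes, and no pair survives to level $J$. By~\eqref{eq:half},
$w^j=a^j+h^j+g^j+2w^{j+1}$. Hence $w-\widehat w=\sum_{j<J}2^jg^j$.
Lemma~\ref{lem:level} gives
$2^jL(w^j)\preceq(1+\eta)^jL(w)\preceq2L(w)$, and so
\[
 |x^\top\vL(w-\widehat w)y|\le2J\eta\sqrt{x^\top L(w)x\cdot y^\top L(w)y}.
\]
Since $2J\eta\le\eps$, the output satisfies~\eqref{eq:approx}. The rows
were counted in Section~\ref{sec:alg}. Each update changes
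polylogarithmically many counters, and Appendix~\ref{app} bounds the
randomness and the precision.\qed

\section{A long-range inequality for arbitrary subspaces}\label{sec:long}

A \emph{flow} is a vector $f\in\R^N$, $N=\binom n2$, indexed by the forward
arcs $(u,v)$ with $u<v$. We extend it by $f(v,u)=-f(u,v)$. Fix integers
$m\ge2$ and $h\ge1$, and set
\begin{gather*}
 \ell=m^h,\qquad d=\frac n{2(\ell+1)},\qquad t=\lceil20\log_2n\rceil,\\
 \tau=\frac1{2^{13}m^4\kappa^6},\qquad s=\frac{\tau nd}{1000t},\qquad
 \lambda=(32\kappa^2)^h .
\end{gather*}
Assume $d\ge\log^2n$. A \emph{random layering} puts each vertex
independently in the \emph{background} $B$ with probability $1/2$, and
otherwise in a uniformly random one of the layers $A_0,\dots,A_\ell$. A
pair is \emph{short} if it lies in $B$ or in $A_j\cup A_{j+1}$ for some
$j<\ell$.

\begin{proposition}\label{prop:long}
Let $\cV\subseteq\R^N$ be a subspace of dimension at most $s$. With
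probability at least $0.9$, all layers have size in $[0.9d,1.1d]$ and there
is a set $P$ of at least $d^2/2$ pairs joining $A_0$ to $A_\ell$ such that
\begin{equation}\label{eq:long}
 \sum_{e\in P}f(e)^2\le2\lambda\ell\sum_{e\text{ short}}f(e)^2
 \qquad\text{for all }f\in\cV .
\end{equation}
\end{proposition}

The rest of this section is the proof. Identify quadratic forms on $\cV$
with symmetric matrices, using an orthonormal basis. Let $\phi_e$ be the
rank-one form $f\mapsto f(e)^2$, and let
$\Phi(S)=\sum_{e\subseteq S}\phi_e$ for a vertex set $S$. Put
$q=(\ell+1)t$ and
\[
 \Gamma=\Phi(B)/q+\zeta I,
\]
where $\zeta>0$ will tend to zero at the end.

\subsection{Reweighting the pairs}

For weights $\omega_e\in(0,1]$ on the pairs disjoint from $B$, write
$X_e=\omega_e\phi_e$ and $Q(S)=\sum_{e\subseteq S}X_e$. For disjoint sets,
let $Q(S,S')$ be the sum of $X_e$ over the pairs joining them.

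\begin{lemma}\label{lem:flat}
There are weights $\omega$, depending only on $B$, such that the expected
number of pairs with $\omega_e<1$ is at most $qs/\tau$. Moreover, with
probability at least $1-n^{-10}$,
\begin{equation}\label{eq:flat}
 X_e\preceq2\tau\bigl(\Gamma+Q(A\cup e)\bigr)
 \quad\text{for every layer $A$ and every pair $e$ disjoint from $B$.}
\end{equation}
\end{lemma}
\begin{proof}
Given $B$, let $S$ contain each vertex outside $B$ independently with
probability $1/q$. Choose $\omega$ to maximize
\[
 \tau\sum_e\ln\omega_e-q^2\,\E_S\ln\det\bigl(\Gamma+Q(S)\bigr).
\]
The maximum exists because $\Gamma\succ0$, so the objective tends to
$-\infty$ as any weight tends to zero. Differentiating in $\ln\omega_e$
gives
\begin{equation}\label{eq:kkt}
 \tau\ge q^2\,\E_S\bigl[\one_{e\subseteq S}\tr\bigl((\Gamma+Q(S))^{-1}X_e\bigr)\bigr]
 =\E_S\tr\bigl((\Gamma+Q(S\cup e))^{-1}X_e\bigr),
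\end{equation}
with equality whenever $\omega_e<1$. By Markov's inequality,
$X_e\preceq2\tau(\Gamma+Q(S\cup e))$ with probability at least $1/2$. A
layer can be coupled to contain $t$ independent copies of $S$. So each
instance of~\eqref{eq:flat} fails with probability at most $2^{-t}$, and a
union bound proves~\eqref{eq:flat}.

The function $M\mapsto\tr((\Gamma+M)^{-1}M)$ is increasing on positive
semidefinite matrices. Summing~\eqref{eq:kkt} therefore gives
\[
 \tau\,|\{e:\omega_e<1\}|\le q^2\,\E_S\tr\bigl((\Gamma+\Phi(S))^{-1}\Phi(S)\bigr).
\]
To average over $B$, partition the vertices independently and uniformly
into $S_0,\dots,S_{2q-1}$. Take $S=S_0$ and $B=S_1\cup\dots\cup S_q$. Given
$B$ and $S$, the mean of $\sum_{i=1}^q\Phi(S_i)$ is $\Phi(B)/q$. By
convexity of the matrix inverse, the expected trace above is at most
\[
 \E\tr\Bigl(\Bigl(\zeta I+\sum_{i=0}^q\Phi(S_i)\Bigr)^{-1}\Phi(S_0)\Bigr)
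 \le\frac s{q+1},
\]
where the last step uses the symmetry of $S_0,\dots,S_q$.
\end{proof}

\subsection{Moving one end by one layer}

\begin{lemma}\label{lem:move}
With probability at least $1-n^{-5}$, all distinct layers $A,A',A''$
satisfy
\begin{equation}\label{eq:move}
 Q(A,A'')\preceq\Bigl(1+\frac1m\Bigr)Q(A',A'')+11m\kappa^2Q(A\cup A')
 +\frac{\Gamma+Q(A'')}{7m}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $B$, and hence $\omega$. For $u\notin B$, let
$Y_u(A)=\sum_{a\in A\setminus\{u\}}X_{ua}$. Put
$\delta=\kappa\sqrt{2\tau}=1/(64m^2\kappa^2)$.

\emph{A vertex sees two layers alike.}
Fix $u$ and two layers $A,A''$. Condition on the layer of $u$ and on the
set $F=(A\cup A'')\setminus\{u\}$. Then $Y_u(A'')-Y_u(A)$ is a sum of the
matrices $X_{ua}$, $a\in F$, with independent uniform signs. Let
$M=\Gamma+Q(F\cup\{u\})$. These matrices sum to at most $M$. The event that
each is at most $2\tau M$ is determined by the conditioning and is implied
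by~\eqref{eq:flat}. On this event,~\ref{c:khin} gives
\begin{equation}\label{eq:star}
 Y_u(A'')\preceq Y_u(A)+\delta\bigl(\Gamma+Q(A\cup A''\cup\{u\})\bigr).
\end{equation}
So~\eqref{eq:star} holds for all $u,A,A''$ with probability at least
$1-2n^{-10}$.

\emph{A layer sees two layers alike.}
Now condition on $A''$ and on $F=A\cup A'$. Then $Q(A,A'')-Q(A',A'')$ is a
sum of the matrices $Y_u(A'')$, $u\in F$, with independent uniform signs.
These matrices sum to $M_2=Q(F,A'')$. Put
\[
 M_1=Q(F)+\delta\bigl(\Gamma+Q(F\cup A'')\bigr).
\]
The event that $Y_u(A'')\preceq M_1$ for all $u\in F$ is determined by the
conditioning. It is implied by~\eqref{eq:star}, because
$Y_u(A)\preceq Q(F)$. On this event, let $\alpha=8m\kappa$ and
$M=\alpha M_1+M_2/\alpha$. Each term is at most $M/\alpha$ and their sum is
at most $\alpha M$. Hence~\ref{c:khin} gives
\begin{align*}
 Q(A,A'')-Q(A',A'')\preceq\kappa M
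 &=8m\kappa^2Q(F)+\frac{\Gamma+Q(F\cup A'')}{8m}+\frac{M_2}{8m}\\
 &\preceq9m\kappa^2Q(F)+\frac{\Gamma+Q(A'')}{8m}
   +\frac{Q(A,A'')+Q(A',A'')}{4m}.
\end{align*}
Rearranging proves~\eqref{eq:move}. Take a union bound over triples of
layers.
\end{proof}

\subsection{From one layer to the whole path}

Assume the conclusion of Lemma~\ref{lem:move}. For distinct layers
$F_0,\dots,F_m$, apply~\eqref{eq:move} to $(F_j,F_{j+1},F_m)$ for
$j=0,\dots,m-2$. Since $(1+1/m)^m\le e$, adding $Q(F_0)+Q(F_m)$ gives
\[
 Q(F_0\cup F_m)\preceq32m\kappa^2\sum_{j<m}Q(F_j\cup F_{j+1})+\Gamma .
\]
Let $\Sigma_i=\sum_{j<\ell/m^i}Q(A_{jm^i}\cup A_{(j+1)m^i})$. Summing over
consecutive groups of $m$ terms yields
$\Sigma_{i+1}\preceq32m\kappa^2\Sigma_i+\ell\Gamma$. Therefore
\[
 Q(A_0,A_\ell)\preceq\Sigma_h\preceq\lambda\ell(\Sigma_0+\ell\Gamma)
 \preceq2\lambda\ell\sum_{e\text{ short}}\phi_e+\lambda\ell^2\zeta I .
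\]

Let $P$ consist of the pairs joining $A_0$ to $A_\ell$ that have
$\omega_e=1$. By Lemma~\ref{lem:flat}, the expected number of other pairs
joining these layers is at most $2qs/(\tau(\ell+1)^2)=d^2/250$. It exceeds
$d^2/5$ with probability at most $0.02$. The layer sizes are as claimed
with probability $1-o(1)$, and then $|P|\ge d^2/2$.

For every $\zeta>0$ we have thus proved the proposition with the extra term
$\lambda\ell^2\zeta\norm f^2$ in~\eqref{eq:long}. There are finitely many
layerings and sets $P$. Along some sequence $\zeta\to0$, the set of good
layerings and their sets $P$ are therefore constant. Taking the limit
proves Proposition~\ref{prop:long}.\qed

\section{The lower bounds}\label{sec:lower}

\subsection{A hidden circulation}

The \emph{inside} pairs are the short pairs and the pairs joining $A_\ell$
to $A_0$. All others are \emph{outside}. Define $x,y\in\R^n$ to vanish on
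$B$ and to equal $\cos\frac{2\pi j}{\ell+1}$ and $\sin\frac{2\pi j}{\ell+1}$
on $A_j$. Let $\Theta$ be the flow $\Theta(u,v)=x_uy_v-x_vy_u$, and put
$\sigma=d/(2\sqrt{\lambda\ell})$. A \emph{gradient} is a flow
$(b_e^\top p)_e$ with $p\in\R^n$.

\begin{lemma}\label{lem:hidden}
Let $\cV$ contain all gradients and have dimension at most $s$. With
probability at least $0.9$, all layers have size at most $1.1d$ and there is
a unit vector $z\perp\cV$, supported on inside pairs, with
$\ip\Theta z\ge\sigma$.
\end{lemma}
\begin{proof}
Take $P$ from Proposition~\ref{prop:long}. Let $\chi$ send one unit from
$A_\ell$ to $A_0$ along each pair of $P$. For $f\in\cV$, inequality
\eqref{eq:long} gives
$\ip\chi f^2\le2\lambda\ell|P|\sum_{e\text{ short}}f(e)^2$. By duality there
is a flow $\chi'$ on short pairs with $\norm{\chi'}^2\le2\lambda\ell|P|$ and
$z'=\chi-\chi'\perp\cV$. Thus $\norm{z'}^2\le3\lambda\ell|P|$.

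Being orthogonal to gradients, $z'$ is a circulation. So it carries the same
net flow $|P|$ from every layer to the next around the ring. Hence
$\ip\Theta{z'}=(\ell+1)\sin\frac{2\pi}{\ell+1}\cdot|P|\ge2|P|$. Normalize
$z'$ and use $|P|\ge d^2/2$.
\end{proof}

\paragraph{Parameters.}
Let $m=2^{\lceil\sqrt{\log_2n}\rceil}$ and
$\lambda_0=(32\kappa^2)^{\sqrt{\log_2n}}$. Both are $n^{o(1)}$. Let $\ell$
be the least power of $m$ with $\ell^3\ge\eps^2n^2\lambda_0\log^2n$. Then
$\ell=(\eps n)^{2/3}n^{o(1)}\le n$, so $\lambda\le\lambda_0$, and
\begin{equation}\label{eq:params}
 s=n^{4/3-o(1)}\eps^{-2/3},\qquad
 \frac{\eps d^2\sqrt{\log n}}\ell=o(\sigma).
\end{equation}
Indeed, the ratio of the second quantity to $\sigma$ is at most
$\eps n\sqrt{\lambda\log n/\ell^3}\le1/\sqrt{\log n}$.

\paragraph{What an approximation reveals.}
Suppose that $w$ is a symmetric weighting plus a flow $g$ placed on the
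forward arcs. Then
\begin{equation}\label{eq:area}
 x^\top\vL(w)y-y^\top\vL(w)x=\sum_{(u,v)}w_{uv}\Theta(u,v)=\ip\Theta g .
\end{equation}
Suppose also that the layers have size at most $1.1d$, the inside arcs have
weight $O(W)$, and the outside arcs have total weight $O(Wd^2/\ell)$. Then
$x$ and $y$ have energy $O(Wd^2/\ell)$. By~\eqref{eq:approx}, an
$\eps$-approximation determines $\ip\Theta g$ to within
$O(\eps Wd^2/\ell)$.

\subsection{Linear sketches}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Let $W=100\sqrt{\log n}$. Our weights lie in $[2W/3,4W/3]$ with probability
$1-o(1)$ and can be rescaled to $[1,2]$. Draw a random layering and a
standard Gaussian flow $X$ on the inside pairs. Let $\widetilde X$ be the
least-norm flow on these pairs with $\partial\widetilde X=\partial X$ and
$\norm{\widetilde X}_\infty\le W/6$. With probability $1-o(1)$, $X$ itself
meets these conditions. Give both arcs of each inside pair weight $W$, and
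add $X-\widetilde X$ to the forward arcs. This graph is Eulerian.

By averaging, fix the sketch matrix and the decoder's randomness. Suppose
that there are at most $s-n$ rows. Let $\cV$ be spanned by the gradients and
by the restrictions of the rows to the forward arcs. Condition on a layering
for which Lemma~\ref{lem:hidden} provides $z$, and write $X=X'+\xi z$ with
$X'\perp z$. Then $\xi$ is a standard Gaussian independent of $X'$.

Since $z\perp\cV$, both $\widetilde X$ and the sketch are functions of $X'$.
By~\eqref{eq:params} and~\eqref{eq:area}, a correct output determines
$\ip\Theta X=\ip\Theta{X'}+\xi\ip\Theta z$ to within $o(\sigma)$. This has
probability $o(1)$. The success probability is therefore at most $0.1+o(1)$,
a contradiction.

It remains to prove the term $n/\eps^2$, for which we may assume
$\eps\le n^{-1/5}$. Take $\lfloor n/d'\rfloor$ disjoint cliques of size
$d'=\lfloor(\eps\log n)^{-2}\rfloor$. Give both arcs of each of their
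$N'=\Theta(nd')$ pairs the weight $W+X_e$, with independent standard
Gaussians $X_e$. An $\eps$-approximation has spectral error $O(\eps Wd')$,
so it determines $X$ up to squared error $O(n\eps^2W^2d'^2)=o(N')$. Given
fewer than $N'/2$ measurements, $X$ is a standard Gaussian on an affine
subspace of dimension at least $N'/2$. It lies in a prescribed ball of that
radius with probability $o(1)$.
\end{proof}

\subsection{Arbitrary streaming algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
An $\eps$-approximation of a symmetric graph preserves all cuts within a
factor $1\pm2\eps$. This needs $\Omega(n/\eps^2)$
bits~\cite[Theorem~2.3]{ACK16}. For the other term, suppose that the
algorithm uses $S\le s/\log n$ bits. Put
\[
 T=n^{100},\qquad\gamma=n^{40},\qquad\beta=n^{41},\qquad
 W=\lceil100\sqrt{T\log n}\rceil .
\]

\emph{The stream.}
First add $T$ to every arc. Then add $T$ independent uniform vectors
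$X_1,\dots,X_T\in\{-1,1\}^N$ to the forward arcs, one batch at a time. Let
$X=\sum_iX_i$. Independently draw a random layering and
$G\sim\mathcal N(0,\gamma^2I_N)$. Let $Y$ be the restriction of $X+G$ to the
outside pairs.

Let $\widetilde X$ be the lexicographically first integer flow with
$\partial\widetilde X=\partial X$, with $|\widetilde X_e|\le W/6$ on inside
pairs, and with $|\widetilde X_e-Y_e|\le\beta$ on outside pairs. With
probability $1-o(1)$, $X$ itself meets these conditions. The last block of
the stream adds $W-T$ to each inside arc and $2\beta-T$ to each outside arc.
In the same updates it subtracts $\widetilde X$ from the forward arcs.

If $X$ meets the conditions, no weight is ever negative. The final graph is
a symmetric weighting plus the circulation $X-\widetilde X$, so it is
Eulerian. Its outside arcs have total weight $O(n^{43})=O(Wd^2/\ell)$. By
averaging, fix the algorithm's randomness.

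\emph{The subspace.}
Let the transcript $\mathcal T$ list the memory state after each batch and
the divergence of each batch. Given $\mathcal T$, the batches are
independent, and $X_i$ is uniform on a subset of $\{-1,1\}^N$ of some
density $p_i$. Each new entry of $\mathcal T$ takes at most $2^S(2n)^n$
values, so $\E\log_2(1/p_i)\le S+n\log_2(2n)$.

Let $\mu_i$ be the conditional mean of $X_i$, and let $\Sigma$ be the
average of the $T$ conditional covariances. Let $\cV$ be spanned by the
eigenvectors of $\Sigma$ with eigenvalue below $1/16$. It contains the
gradients, because $\mathcal T$ fixes all divergences. Write $r=\dim\cV$ and
let $P_\cV$ be the orthogonal projection onto it.

We have $\tr(P_\cV\Sigma)<r/16$. Applying Markov's inequality twice, for at
least half of the indices $i$ the event $\norm{P_\cV(X_i-\mu_i)}^2<r/4$ has
conditional probability at least $1/2$. For these indices,
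Lemma~\ref{lem:ball} gives $p_i\le4e^{-cr}$. Averaging over $i$ and
$\mathcal T$ shows that $\E r=O(S+n\log n)=o(s)$. Thus $r\le s$ with
probability $1-o(1)$. The layering is independent of $\cV$, so
Lemma~\ref{lem:hidden} provides $z$ with probability at least $0.9-o(1)$.
Condition on such a transcript and layering.

\emph{Gaussian comparison.}
Let $Z\sim\mathcal N(\sum_i\mu_i,T\Sigma)$ be independent of $G$. For any
measurable set $\mathcal A$, the function $v\mapsto\Pr[v+G\in\mathcal A]$
has third derivative $O(\gamma^{-3})$ in every unit direction. Replace the
batches one at a time by Gaussians with the same mean and covariance. By
Taylor's theorem, each replacement changes the probability of $\mathcal A$
by $O(N^{3/2}\gamma^{-3})$. Hence $X+G$ and $Z+G$ have total variation
distance $O(Tn^3\gamma^{-3})=o(1)$.

\emph{Conclusion.}
The output and $\widetilde X$ are now functions of $Y$. With probability
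$1-o(1)$ we have $|\ip\Theta G|\le n^{42}=o(\sqrt T\sigma)$.
By~\eqref{eq:params} and~\eqref{eq:area}, a correct output then yields a
function of $Y$ that is within $o(\sqrt T\sigma)$ of $\ip\Theta{X+G}$. This
event depends only on $X+G$, so we may replace $X+G$ by $Z+G$.

Since $z\perp\cV$, we have $\Sigma\succeq zz^\top/16$. Therefore $Z+G$ is
distributed as $Z'+\frac14\sqrt T\,\xi z$, where $Z'$ is Gaussian and $\xi$
is an independent standard Gaussian. The vector $z$ vanishes on outside
pairs, so the estimate is a function of $Z'$. Given $Z'$, the target is
Gaussian with standard deviation at least $\sqrt T\sigma/4$. The event thus
has probability $o(1)$, and the algorithm succeeds with probability at most
$0.1+o(1)$. This is a contradiction.
\end{proof}

\appendix
\section{Implementation details}\label{app}

\paragraph{Randomness.}
The colorings are stored explicitly in $\tO(n)$ bits. Statements
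\ref{c:chern}--\ref{c:lev} follow from scalar or trace moments of order
$O(\log n)$, by the Khintchine and Rosenthal inequalities~\cite{MJC14}. Such
moments are unchanged when the variables are only $O(\log n)$-wise
independent. We therefore draw each vector $\xi_j$, and each sampling layer
in Lemma~\ref{lem:spec}, from its own $O(\log n)$-wise independent family.
CountSketch needs only four-wise independence. Each table then has a seed of
polylogarithmic length, and each coefficient takes polylogarithmic time to
compute.

\paragraph{Precision.}
For polynomially bounded integer weights, every counter is an integer with
polylogarithmically many bits. We may assume $\eps\ge1/n$, since otherwise
$w$ is stored exactly. The decoder solves sparse diagonally dominant systems
of polynomial condition number. An iterative method does this to any inverse
polynomial accuracy, in polynomial time and near-linear space. The tests in
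Lemma~\ref{lem:spec} have constant slack, so this accuracy suffices there.

When computing $h^j$, round each routed flow and restore its exact
divergence along a spanning forest of $\widetilde r_c$. This changes
$\widehat w$ by a circulation on edges of $w$ with arbitrarily small inverse
polynomial entries. Resistances within a component of $w$ are at most $n$,
so by~\eqref{eq:two-forms} the added error is negligible.

\paragraph{Extracting an Eulerian graph.}
Let $w$ be Eulerian, so that $\vL(w)+\vL(w)^\top=L(w)$. Let $\widehat L$ be
an $\eps$-approximation with $\eps\le1/10$. Then
$\widehat U=\widehat L+\widehat L^\top$ lies between $(1-2\eps)L(w)$ and
$(1+2\eps)L(w)$. Consider the Eulerian graphs $w'\ge0$ that satisfy
\[
 |x^\top(\vL(w')-\widehat L)y|\le3\eps\sqrt{x^\top\widehat Ux\cdot y^\top\widehat Uy}
 \qquad\text{for all }x,y .
\]
They form the feasible set of a semidefinite program that depends only on
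$\widehat L$. This set contains $w$, and each of its members is an
$O(\eps)$-approximation of $w$. Finding one and sparsifying it offline
by~\cite{CKP17} gives an Eulerian $O(\eps)$-approximation with
$\tO(n/\eps^2)$ arcs. This optional step needs no further access to the
stream, but its working memory is not included in the bounds of
Theorem~\ref{thm:upper}.

\end{document}
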